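\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{gluingtheorem}[theorem]{Gluing Theorem}
\newtheorem{contractiontheorem}[theorem]{Contraction Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\bp}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\title{Infinitely many minimal two-spheres in manifolds with positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
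Suppose that $S^n$ carries a generic Riemannian metric, which has positive isotropic curvature if $n\ge4$. We show that it contains infinitely many geometrically distinct prime minimal two-spheres, and we compute the Morse indices of an infinite sequence of them. If the sectional curvatures lie in $(1/2,1]$, we also show that there are at least $p_3(\lambda-n+2)$ embedded minimal two-spheres of index $\lambda$ and area less than $8\pi$ throughout the range $n-2\le\lambda\le4n-8$. Here $p_3(k)$ counts the Schubert $k$-cells of $G_3(\R^{n+1})$. This count is sharp. Moore and Ream had obtained it, without embeddedness or the area bound, for $\lambda\le2n-5$.
\end{abstract}

\section{Introduction}

Let $M$ be a Riemannian manifold of dimension $n\ge3$. A {\em minimal two-sphere} in $M$ is a nonconstant critical point $f:S^2\to M$ of the energy
$$E(f)=\frac12\int_{S^2}|df|^2\,dA .$$
Such a map is a branched conformal minimal immersion, and $E(f)$ is its area. The six-dimensional group $\widehat{\mathcal G}$ of conformal and anticonformal transformations of $S^2$ preserves $E$, and we count minimal two-spheres as {\em geometrically distinct} when they lie on different orbits. We call $f$ {\em prime} if it is not a nontrivial branched cover of another minimal two-sphere. We write $\ind f$ for the Morse index of $d^2E(f)$, and $\nul f$ for the dimension of its kernel minus six. If $\nul f=0$, then $f$ is {\em nondegenerate}.

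Moore's Bumpy Metric Theorem \cite[Theorem 5.1.1]{Mo2} says that for a residual set of metrics on a compact manifold, every prime minimal two-sphere is immersed and nondegenerate. We call a metric {\em generic} if it has this property and is also bumpy in the sense of White \cite{Wh}, which is again a residual condition.

How many prime minimal two-spheres must a generic metric on $S^n$ have? The model for this question is the theorem of Ballmann, Thorbergsson and Ziller \cite{BTZ}, who found a closed geodesic for each Schubert cell of $G_2(\R^{n+1})$ on a generic $1/4$-pinched sphere. Moore \cite{Mo1} found $\binom{n+1}3$ minimal two-spheres under a much stronger pinching assumption. Moore and Ream \cite{MR} relaxed the assumption, at the cost of restricting the index.

To state their result, recall that a complex two-plane $\sigma\subset T_pM\otimes\mathbb C$ is {\em half-isotropic} if it has a basis $v,w$ with $\langle v,v\rangle=\langle v,w\rangle=0$, and {\em isotropic} if also $\langle w,w\rangle=0$. Let $K_i(\sigma)$ be the complex sectional curvature of a half-isotropic plane. Let $K_r(\widehat\sigma)$ be the sectional curvature of the real plane spanned by the real and imaginary parts of $v$. The Main Theorem of \cite{MR} says that a generic metric on $S^n$, $n\ge4$, with
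\begin{equation}\label{MRcond}
K_i(\sigma)>\tfrac13K_r(\widehat\sigma)>0
\end{equation}
has at least $p_3(\lambda-n+2)$ prime minimal two-spheres of index $\lambda$, for $n-2\le\lambda\le2n-5$. Here $p_3(k)$ is the number of Schubert $k$-cells in $G_3(\R^{n+1})$. Condition (\ref{MRcond}) holds when $1/2<K_r\le1$.

In dimension three, Wang and Zhou have found four embedded minimal spheres for bumpy metrics \cite{WZ1} and two for all metrics \cite{WZ2}, following work of Haslhofer and Ketover \cite{HK}. Special metrics with infinitely many minimal two-spheres are known \cite{Cal,HNR}, but all of the general lower bounds above are finite.

The range treated in \cite{MR} covers about a third of the degrees $0\le k\le3(n-2)$ in which $p_3(k)\neq0$. Our first theorem covers all of them.

\begin{theorem}\label{T:pinched}
Let $M$ be compact and simply connected, of dimension $n\ge3$, with $1/2<\delta\le K_r\le1$.
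\begin{enumerate}
\item Every minimal two-sphere of area less than $8\pi$ is embedded, and at least one has area at most $4\pi/\delta$.
\item Suppose that those of area at most $4\pi/\delta$ are nondegenerate, as they are for a generic metric. Then at least $p_3(\lambda-n+2)$ of them have index $\lambda$, for every $\lambda$ with $n-2\le\lambda\le4n-8$. In all there are at least $\binom{n+1}3$.
\item There are metrics arbitrarily near the round one for which all the bounds in 2 are equalities.
\end{enumerate}
\end{theorem}

Our main result is that without an area bound the number of minimal two-spheres is infinite, and that no pinching is needed for this.

\begin{maintheorem}\label{T:main}
Let $M$ be a compact manifold of dimension $n\ge3$ with a generic metric.
\begin{enumerate}
\item If some prime minimal two-sphere has positive index, then there are infinitely many geometrically distinct prime minimal two-spheres. The number with area at most $A$ grows at least linearly in $A$.
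\item The hypothesis of 1 holds if $n\ge4$, $M$ has positive isotropic curvature and its universal cover is not contractible. It also holds for every generic metric on $S^3$.
\item Suppose that $M=S^n$, and that either $n=3$ or $K_i>0$. Then there is a prime minimal two-sphere of index $\lambda$ for every sufficiently large $\lambda\equiv-4 \pmod{n+1}$.
\end{enumerate}
\end{maintheorem}

Both 2 and 3 apply to every metric covered by \cite{MR}, and to generic pointwise $1/4$-pinched metrics on $S^n$. The theorem follows from a local statement, which needs no hypothesis on curvature.

\begin{gluingtheorem}\label{T:glue}
Let $h:S^2\to M$ be a nondegenerate minimal immersion of index $\lambda_0\ge1$ into any Riemannian manifold. There is a $c>0$ such that for every sufficiently large integer $m$ there is a minimal immersion $f_m:S^2\to M$ with
\begin{gather*}
(m+1)E(h)-e^{-cm}<E(f_m)<(m+1)E(h),\\
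\ind f_m\le(m+1)(\lambda_0+3)-4\le\ind f_m+\nul f_m .
\end{gather*}
The images of the $f_m$ converge to the image of $h$.
\end{gluingtheorem}

The construction is inspired by the doublings of Kapouleas and McGrath \cite{KM}, and above all by the work of Chu and Stern \cite{CS}. In a generic three-manifold, Chu and Stern join two copies of an index one minimal surface by many catenoidal necks, which they position by minimizing a Coulomb energy. Their surfaces have large genus. We instead join a central copy of $h$ to $m$ further copies, with one neck for each, so that the genus is zero.

The energy in \S\ref{S:interaction} is a vector-valued version of that in \cite{CS}, and the idea of minimizing it for large $m$ is theirs. We do not use the gluing theorems of these papers. Working with harmonic maps lets us treat any codimension and any index, and we do not need the minimum to be nondegenerate.

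Theorem \ref{T:pinched} follows the Morse-theoretic plan of \cite{Mo1,MR}. The new ingredient is a sharp comparison with the round sphere.

\begin{contractiontheorem}\label{T:contract}
Let $M$ be a compact connected $n$-manifold, $n\ge2$, with $K_r\ge1$, and suppose that the injectivity radius at some point exceeds $\pi/2$. Then there is a $1$-Lipschitz map of odd degree from the unit sphere $S^n$ onto $M$.
\end{contractiontheorem}

We construct this map by a gradient flow, in the manner of the gradient exponential map of Alexandrov geometry \cite{Pe}, whose spherical version is defined on a hemisphere. For $n=2$ a stronger result is proved in \cite{AHZ}.

Two questions remain open. For a generic metric on $S^n$, $n\ge4$, with no curvature hypothesis, we cannot exclude that every prime minimal two-sphere has index zero. Also, we do not extend Theorem \ref{T:pinched} to $1/4$-pinching or to the pointwise condition (\ref{MRcond}). The low index count of \cite{MR} under (\ref{MRcond}) is neither used nor reproved here.

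In \S\ref{S:interaction} we find a stable minimum of the interaction energy of the necks. We build approximate solutions in \S\ref{S:approx} and correct them, subject to finitely many constraints, in \S\ref{S:linear}. In \S\ref{S:reduced} we compare the resulting function of the parameters with the interaction energy, and in \S\ref{S:infinite} we prove Theorems \ref{T:glue} and \ref{T:main}. The last two sections, which are independent of the others, prove Theorems \ref{T:contract} and \ref{T:pinched}.

\section{The interaction energy}\label{S:interaction}

Until the end of \S\ref{S:infinite}, $h$ is as in Theorem \ref{T:glue}. We may assume that $M$ is an open subset of some $\R^d$, with a Riemannian metric $g$. To see this, embed $M$ in $\R^d$, identify a tubular neighborhood with the normal bundle, and give it the metric $(1+|v|^2)g+|\nabla v|^2$, where $\nabla$ is a metric connection. A map $(f,v)$ then has energy
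$$E(f)+\frac12\int\bigl(|v|^2|df|^2+|\nabla v|^2\bigr).$$
Scaling $v$ shows that minimal two-spheres have $v=0$. The added term is positive definite in $v$, so it changes neither index nor nullity.

We write $\langle\cdot,\cdot\rangle$ for $g$ and a dot for the Euclidean product. Orthogonality of $\R^d$-valued functions on $S^2$ refers to the dot and the round area form $dA$. Let
$$Q(V,W)=d^2E(h)(V,W)=\int\mathcal JV\cdot W\,dA .$$
The kernel $\cK$ of $\mathcal J$ consists of the six-dimensional space of conformal vector fields tangent to $h$.

Let $N$ be the normal bundle of $h$, and let $L$ be the Jacobi operator for area on $N$. The form $Q$ exceeds the second variation of area by a multiple of the squared norm of the trace-free part of the variation of the induced metric \cite{EM}. On $S^2$ this term can always be removed by adding a tangential field. Thus each normal field $\varphi$ is the normal part of a field $W$ with
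\begin{equation}\label{QL}
Q(V,W)=\int\langle V^\perp,L\varphi\rangle\,dA_h\quad\text{for all }V .
\end{equation}
It follows that $L$ is invertible and has index $\lambda_0$.

For $p\in S^2$ let $z$ be a stereographic coordinate centered at $p$, scaled so that $\iota_p=dh_p:\mathbb C\to\R^d$ is isometric for $g$. It is unique up to rotation. If $b\in N_p$, then $b$ is normal to the values of $\cK$ at $p$, so there is a unique $\Gamma_{p,b}\perp\cK$ with
$$Q(\Gamma_{p,b},W)=2\pi\langle b,W(p)\rangle\quad\text{for all smooth }W .$$
By the Hadamard parametrix construction, the Green's kernel of an operator of Laplace type on a surface, multiplied by $2\pi$, has the form $-U\log\dist+U'$ near the diagonal. Here $U$ and $U'$ are smooth, and $U$ is the identity on the diagonal. In particular
\begin{equation}\label{Gamma}
\Gamma_{p,b}(z)=-b\log|z|+c_pb+O(|b||z|^{1/2}),
\end{equation}
and this may be differentiated twice with respect to $\log|z|$ and $\arg z$. Set
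$$G(p',p)b=\Gamma_{p,b}(p')^\perp,\qquad R(p)b=(c_pb)^\perp .$$
By (\ref{QL}), $G$ is $2\pi$ times the Green's kernel of $L$.

For distinct points $\bp=(p_1,\dots,p_m)$ and vectors $b_i\in N_{p_i}$, let
$$\mathcal C(\bp,b)=\sum_{i\ne j}\langle b_i,G(p_i,p_j)b_j\rangle+2\sum_i\langle b_i,R(p_i)b_i\rangle .$$
Let $Y_m$ be the manifold of triples $y=(\bp,\beta,x)$ with $0\ne\beta_i\in N_{p_i}$, $\sum|\beta_i|^2=1$ and $x\in\R^m$. Its dimension is $m(d+1)-1$. The {\em interaction energy} is
$$H(y)=\mathcal C(\bp,\beta)+\sum_i|\beta_i|^2\bigl(e^{x_i}-x_i-1-\log|\beta_i|^2\bigr).$$
It need not be bounded below, since opposite charges attract. We show that it has a stable local minimum.

\begin{proposition}\label{P:min}
There is a $c>0$ such that for all large $m$ there are a compact smooth domain $\Omega\subset Y_m$, an interior point $y_0$ and a number $H_0\le-cm$ with the following properties. On $\Omega$,
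$$\dist(p_i,p_j)\ge m^{-10},\quad|\beta_i|\ge\frac1{3\sqrt m},\quad|x_i|\le1,\quad|H-H_0|\le2m^{-12},$$
and $H\ge H(y_0)+\frac12m^{-12}$ on $\partial\Omega$.
\end{proposition}

\begin{proof}
Let $\Theta_t$ be the heat kernel of the round sphere, and let $k_{s,t}=2\pi\int_s^t\Theta_\sigma\,d\sigma$ for $0\le s<t\le2$. These kernels are nonnegative and positive semidefinite. The Gaussian bounds give
\begin{gather*}
k_{s,t}\le C\log(t/s),\qquad|\nabla k_{s,1}|\le Cs^{-1/2},\\
k_{0,t}\le Ce^{-c\dist^2/t}\ \text{ if }\dist^2\ge t,\qquad k_{s,s+t}\ge c\ \text{ if }s\le t,\ \dist^2\le t .
\end{gather*}
Embed $N$ isometrically in a trivial bundle, with orthogonal projections $\Pi_p$ onto the fibers of $N$. Then $G(p,p')=\Pi_p(k_{0,1}+S)(p,p')$, where the matrix $S$ is H\"older continuous of exponent $1/2$, as is $R$.

Put $s=m^{-22}$ and $\kappa=m^{-12}$. Define $\tilde H$ by replacing $k_{0,1}$ with $k_{s,1}$ in $H$. This function remains continuous when points collide or charges vanish, and we allow both. Its minimum $H_0=-\Lambda$ is attained with $x=0$.

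\medskip\noindent{\bf Step 1: $\Lambda\ge cm$.} Let $\varphi$ be an eigensection of $L$ with negative eigenvalue. Choose the $p_i$ independently at random, with distribution proportional to $dA_h$. Since $\iint\langle\varphi,G\varphi\rangle<0$, the regularized $\mathcal C$ of the charges $\varphi(p_i)$ has expectation at most $-cm^2$. Choose a configuration that does at least this well, and normalize the charges. As $\sum|\varphi(p_i)|^2\le Cm$ and $-\sum|\beta_i|^2\log|\beta_i|^2\le\log m$, the claim follows.

\medskip
In the next steps we consider any $(\bp,\beta)$ with $\tilde H(\bp,\beta,0)\le H_0+\kappa$, and we set
$$u(p)=\Pi_p\sum_j(k_{s,1}+S)(p,p_j)\beta_j .$$
The $j$-th term has size at most $C|\beta_j|\log m$.

\medskip\noindent{\bf Step 2: the charges are comparable.} The gradient of $\tilde H$ along the unit sphere of $\beta$'s has $C^{1/2}$ norm at most $Cm^2$. Taking a step of length $\kappa^{2/3}$ against the gradient shows that its norm at $\beta$ is at most $Cm^2\kappa^{1/3}=Cm^{-2}$. Its $i$-th component is $2(u(p_i)-\tilde H\beta_i)+O(\log m)$. Therefore
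\begin{equation}\label{EL}
|u(p_i)+\Lambda\beta_i|\le C\log m .
\end{equation}
Let $\beta_j$ be the longest charge, so that $|\beta_j|\ge m^{-1/2}$ and $|u(p_j)|\ge c\sqrt m$. Suppose that $|u(p_i)|\le\frac12|u(p_j)|$. Move $p_i$ to $p_j$, and replace $\beta_i$ by the vector of the same length in the direction of $-u(p_j)$. This changes $\tilde H$ by at most
$$-2|\beta_i|\bigl(|u(p_j)|-|u(p_i)|-C\log m\bigr)\le0,$$
so (\ref{EL}) applies to the new configuration. It gives $\Lambda|\beta_i|\ge|u(p_j)|-C\log m$. If instead $|u(p_i)|>\frac12|u(p_j)|$, we apply (\ref{EL}) directly. In both cases $|\beta_i|\ge|\beta_j|/3\ge1/(3\sqrt m)$.

\medskip\noindent{\bf Step 3: nearby charges are aligned.} Let $t\le m^{-16}$. Move a single point $p_i$ at random with distribution $\Theta_t(p_i,\cdot)$, carrying $\beta_i$ along by parallel transport. This averages $k_{s,1}$ to $k_{s+t,1+t}$, so the expected change in $\tilde H$ is
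$$-2\sum_{j\ne i}\langle\beta_i,\beta_j\rangle k_{s,s+t}(p_i,p_j)+O(mt^{1/4}).$$
The change is at least $-\kappa$, and hence
\begin{equation}\label{avg}
\sum_{j\ne i}\langle\beta_i,\beta_j\rangle k_{s,s+t}(p_i,p_j)\le m^{-2}\quad\text{for each }i .
\end{equation}
Take $t=m^{-16}$, sum over $i$, and add the diagonal terms. The total is at most $C\log m$. The Cauchy--Schwarz inequality for the semidefinite kernel $k_{s,s+t}$ then gives
$$\Bigl|\sum_jk_{s,s+t}(p,p_j)\beta_j\Bigr|\le C\log m\quad\text{for all }p .$$
The rest of $u$, which involves $k_{s+t,1}+S$, varies by at most $C$ over a distance $m^{-9}$. So if $\dist(p_i,p_j)\le m^{-9}$, then (\ref{EL}) gives $|\beta_i-\beta_j|\le C(\log m)/m$. By Step 2, $\langle\beta_i,\beta_j\rangle\ge1/(10m)$ for such pairs.

\medskip\noindent{\bf Step 4: the points are separated.} Apply (\ref{avg}) with $t=m^{-20}$. The terms with $\dist(p_i,p_j)>m^{-9}$ are $O(e^{-cm^2})$, and the others are nonnegative. A pair at distance at most $m^{-10}$ would contribute at least $c/m$, which is impossible.

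\medskip
Thus the separation and charge bounds hold on $\{\tilde H\le H_0+\kappa\}$. They imply that $|x_i|\le1$ and $|H-\tilde H|\le Cme^{-cm^2}$ there, so this set is a compact subset of $Y_m$. Let $y_0$ minimize $\tilde H$, and let $\Omega$ be a smooth domain within this set whose interior contains $\{\tilde H\le H_0+\frac34\kappa\}$.
\end{proof}

\section{Approximate solutions}\label{S:approx}

The $i$-th neck is described by a position $p_i$, a radius $\tau_i>0$, a twist $\theta_i\in\R$ and a flux $b_i\in N_{p_i}$. Write $a=(\bp,\tau,\theta,b)$ and $\eps=(\sum\tau_i^2)^{1/2}$. Let $\mathcal P_m$ be the open set of parameters with
\begin{equation}\label{params}
\eps<\eps_0,\quad m<\eps^{-\eta},\quad\dist(p_i,p_j)>\eps^\eta,\quad\tau_i>\eps^{1+\eta},\quad|b_i|<\eps^{1-\eta}.
\end{equation}
This set is preserved when $(\tau,b)$ is multiplied by a number in $(0,1]$.

We write $A\lesssim B$, or $A=\cO(B)$, if $|A|\le C\eps^{-\nu\eta}B$, where $\nu$ is an absolute constant and $C$ depends only on $g$, $h$ and $\eta$. Thus $m\lesssim1$ and $\log(1/\eps)\lesssim1$. Only finitely many $\nu$ occur. We fix $\eta>0$ so small that $\nu\eta<1/100$ for all of them, and then take $\eps_0$ small. Both are independent of $m$.

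Let $\phi_0$ be the identity of $S^2$. In the coordinate $z$ centered at $p_i$, define an anticonformal transformation $\phi_i$ and cylindrical coordinates $(s,\vartheta)$ by
$$z=\tau_ie^{s+\sqrt{-1}\,\vartheta},\qquad w=\phi_i(z)=\frac{\tau_i^2e^{\sqrt{-1}\,\theta_i}}{\bar z}=\tau_ie^{-s+\sqrt{-1}(\vartheta+\theta_i)} .$$
Put $\rho=\eps^{2/3}$. The $i$-th {\em neck} is the annulus $Z_i=\{|z|\le2\rho,\ |w|\le2\rho\}$, a cylinder of length $\lesssim1$. Removing the necks leaves a central piece $P_0$ and discs $P_i=\{|w|>2\rho\}$. Each $P_k'=\phi_k(P_k)$ is $S^2$ minus well separated discs of radius $2\rho$.

Fix a smooth function $\chi(s)$ which equals $1$ for $s\le0$ and $0$ for $s\ge1$. It defines a function $\chi_i$ on $S^2$ which is locally constant outside $Z_i$. Let $\cK_0=\cK$, and let $\cK_i$ be the four-dimensional space of fields in $\cK$ that vanish at $p_i$.

Write $\Gamma_i=\Gamma_{p_i,b_i}$ and $u_i=\sum_{j\ne i}\Gamma_j(p_i)$. Let $T_i\in\cK$ be orthogonal to $\cK_i$, with $T_i(p_i)=-(2c_{p_i}b_i+u_i)^\top$. The models for the sheets and the necks are
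\begin{gather*}
h_0=h-\sum_j\Gamma_j,\qquad h_i=h+\Gamma_i+T_i,\\
\gamma_i=\bigl(h(p_i)+b_i\log\tau_i-c_{p_i}b_i-u_i\bigr)+\iota_{p_i}(z+w)+b_is .
\end{gather*}
The map $\gamma_i$ is harmonic for a constant metric, and it is a catenoid when $\theta_i=0$ and $|b_i|=2\tau_i$. Set
$$\ell_i^0=-2b_i\log\tau_i+2R(p_i)b_i+\sum_{j\ne i}G(p_i,p_j)b_j\in N_{p_i}.$$
The three quantities $\rho^2$, $\eps\rho^{1/2}$ and $\eps^2/\rho$ all equal $\eps^{4/3}$. So (\ref{Gamma}) gives, with two derivatives in $(s,\vartheta)$,
\begin{equation}\label{match}
\begin{aligned}
h_0&=\gamma_i+\cO(\eps^{4/3})&&\text{for }\rho\le|z|\le8\rho,\\
h_i\circ\phi_i&=\gamma_i+\ell_i^0+\cO(\eps^{4/3})&&\text{for }\rho\le|w|\le8\rho .
\end{aligned}
\end{equation}
Define $f^0:S^2\to M$ to be $h_k\circ\phi_k$ on $P_k$ and $\gamma_i+\ell^0_i\chi_i$ where $|z|,|w|\le\rho$. On the remaining annuli, interpolate with a fixed cutoff function of $|z|/\rho$ or $|w|/\rho$.

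We treat the mismatch $\ell_i^0$ as an approximate value of a new unknown $\ell_i\in N_{p_i}$. For $f:S^2\to M$ put $D=df-\sum\ell_i\,d\chi_i$. With multipliers $\mu_k\in\cK_k$, define
\begin{align*}
\mathcal F(f,\ell)&=\frac12\int g(f)(D,D)\,dA-2\pi\sum_i\langle b_i,\ell_i\rangle,\\
\mathcal L(f,\ell,\mu)&=\mathcal F(f,\ell)+\sum_{k=0}^m\int(f\circ\phi_k^{-1}-h)\cdot\mu_k\,dA .
\end{align*}
Both depend smoothly on $a$, and $\mathcal L(f,0,0)=E(f)$. The derivative of $\mathcal F$ in $f$ is represented by
$$\mathcal T(f,\ell)=-\dv\bigl(g(f)D\bigr)+\tfrac12g'(f)(D,D),$$
and $\mathcal T\,dA$ is conformally invariant.

Let $D^0=df^0-\sum\ell_i^0d\chi_i$, and define a weight $\omega\ge1$ by $\omega^2dA=\sum_k\phi_k^*dA$. The following estimates come directly from the definitions.
\begin{enumerate}
\item[(i)] On $P_k'$, the function $U=f^0\circ\phi_k^{-1}-h$ satisfies $\mathcal JU=0$, $|U|\lesssim\eps$, $|dU|\lesssim\eps^{1/3}$ and $\|dU\|_{L^2}\lesssim\eps$.
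\item[(ii)] We have $\omega^2dA\lesssim\phi_k^*dA$ on $P_k$, and $\omega^2dA\lesssim\rho^2ds\,d\vartheta$ on $Z_i$.
\item[(iii)] Everywhere, $|df^0|^2+|D^0|^2+|\dv D^0|\lesssim\omega^2\lesssim\eps^{-4}$.
\end{enumerate}
For (iii) on the necks, note that $|b_i|+|\ell_i^0|\lesssim\tau_i\le\max(|z|,|w|)$. Also $\dv D^0$ vanishes there except in the interpolation regions.

Define exponents by $1/r=1-\eta$ and $1/q=1/2-\eta$, so that $L^r_2\subset L^q_1\subset C^0$ on the round sphere. Since $r-1$ and $q-2$ are $O(\eta)$, conformal rescaling costs only a factor $\lesssim1$, and
\begin{equation}\label{norms}
\|\omega\|_{L^q}+\|f^0\|_{L^r_2}+\|\chi_i\|_{L^r_2}\lesssim1 .
\end{equation}

\begin{lemma}\label{L:error}
At $(f^0,\ell^0,0)$, the derivatives of $\mathcal L$ in $\ell$ and $\mu$ are $\cO(\eps^{4/3})$, and $\|\mathcal T\|_{L^r}\lesssim\eps^{4/3}$.
\end{lemma}

\begin{proof}
On $P_k'$ we have $|\mathcal T|\le C(|U|^2+|dU|^2)$ by (i), and this has integral $\lesssim\eps^2$. On $Z_i$, in the cylindrical metric, $|\dv D^0|\lesssim\eps^{4/3}$ and $|df^0||D^0|+|D^0|^2\lesssim\rho^2$. Hence $\|\mathcal T\|_{L^1}\lesssim\eps^{4/3}$, and interpolation with the bound from (iii) gives the $L^r$ estimate.

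On the support of $d\chi_i$ we have $g(f^0)=g(h(p_i))+\cO(\eps)$, and the mean of $D^0(\partial_s)$ over each circle is $b_i$. As $\int\chi'\,ds=-1$, the two terms of $\partial\mathcal F/\partial\ell_i$ cancel up to $\cO(\eps^2)$. Finally, $h_k-h$ is orthogonal to $\cK_k$, and $f^0\circ\phi_k^{-1}=h_k$ outside a set of area $\lesssim\rho^2$.
\end{proof}

\section{The constrained problem}\label{S:linear}

Let $\mathcal H$ be the space of pairs $X=(V,\ell)$ with $V\in L^2_1(S^2,\R^d)$ and $\ell\in(\R^d)^m$, normed by
$$\|X\|^2=\int\bigl(|dV|^2+\omega^2|V|^2\bigr)dA+|\ell|^2 .$$
Write $V_k=V\circ\phi_k^{-1}$ and $DV=dV-\sum\ell_id\chi_i$. The Hessian of $\mathcal F$ at $(f^0,\ell^0)$ extends to the form
$$B(X,X)=\int g(DV,DV)+2g'[V](D^0,DV)+\tfrac12g''[V,V](D^0,D^0)$$
on $\mathcal H$, with coefficients evaluated at $f^0$. Its norm is $\lesssim1$. By (i), the coefficients of $B$ on $P_k'$ differ from those of $Q$ by $\cO(\eps^{1/3})$. Let
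$$\mathcal N=\{X:\ V_k\perp\cK_k\text{ for all }k,\ \ell_i\in N_{p_i}\text{ for all }i\}.$$

\begin{lemma}\label{L:linear}
The restriction of $B$ to $\mathcal N$ has index $(m+1)\lambda_0$, and it has an inverse of norm $\lesssim1$. The $6(m+1)$ linear conditions defining $\mathcal N$ have a right inverse of norm $\lesssim1$.
\end{lemma}

\begin{proof}
Let $\mathcal E_-$ be the span of the eigenfunctions of $\mathcal J$ with negative eigenvalue, and let $\mathcal E=\mathcal E_-\oplus\cK$. Let $\mathcal H_+$ consist of the $X$ with $V_k\perp\mathcal E$ for all $k$.

\medskip\noindent{\bf Step 1: $\|X\|^2\lesssim B(X,X)$ on $\mathcal H_+$.} Set
$$\|X\|_*^2=\int|DV|^2+\sum_k\int_{P_k'}|V_k|^2 .$$
Harmonic extension across the missing discs is bounded from $L^2_1(P'_k)$ to $L^2_1(S^2)$ by a uniform constant, since the discs of twice the radius are disjoint. Hence the means of $V$ over the two boundary circles of $Z_i$ are $\lesssim\|X\|_*$. On the cylinder $Z_i$, the function $V-\ell_i\chi_i$ has differential $DV$. Integrating along the cylinder gives
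$$|\ell_i|^2+\int_{Z_i}|V|^2ds\,d\vartheta\lesssim\|X\|_*^2 .$$
By (ii), it follows that
\begin{equation}\label{star}
\|X\|\lesssim\|X\|_*,\qquad\int_{Z_i}\omega^2|V|^2dA\lesssim\rho^2\|X\|_*^2 .
\end{equation}

Let $Q_k$ be the integral defining $Q$, taken over $P'_k$ only, and let $\Pi$ be the $L^2$ projection onto $\mathcal E$. We claim that for small $\eps$, with uniform constants,
$$Q_k(V_k,V_k)\ge c\|V_k\|^2_{L^2_1(P_k')}-C\,|\Pi(1_{P_k'}V_k)|^2 .$$
If not, take a sequence of counterexamples of norm one with $\eps\to0$, $c\to0$ and $C\to\infty$. A subsequence of their extensions converges weakly in $L^2_1$ and strongly in $L^2$ to some $V\perp\mathcal E$. The area of the missing discs tends to zero, so lower semicontinuity gives $Q(V,V)\le0$, and hence $V=0$. The lower order terms of $Q_k$ then tend to zero while its leading term stays bounded below by a positive constant. This is a contradiction.

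For $X\in\mathcal H_+$ we have $|\Pi(1_{P'_k}V_k)|\lesssim\rho\|X\|$. On the necks the integrand of $B$ is at least $c|DV|^2-C|D^0|^2|V|^2$. Adding these estimates and using (\ref{star}), we get $B(X,X)\ge(c-\cO(\eps^{1/3}))\|X\|_*^2$, which completes Step 1.

\medskip\noindent{\bf Step 2: gluing eigenfunctions.} Given $W=(W_0,\dots,W_m)\in\mathcal E^{m+1}$, define $\tilde W\in\mathcal H$ as follows. Its $\ell$-component is $\ell_i=W_i(p_i)-W_0(p_i)$. Its $V$-component is $W_k\circ\phi_k$ on $P_k$ and $W_0(p_i)+\ell_i\chi_i$ where $|z|,|w|\le\rho$, with the same interpolation as before. Then $\|\tilde W\|\lesssim|W|$ and $\|(\tilde W)_k-W_k\|_{L^2}\lesssim\rho|W|$.

Both $D\tilde W$ and $D^0$ are small on the necks, with $L^2$ norms $\lesssim\rho|W|$ and $\lesssim\rho$. The discs $S^2\setminus P'_k$ have area $\lesssim\rho^2$. So for every $X\in\mathcal H$,
$$B(X,\tilde W)=\sum_k\int V_k\cdot\mathcal JW_k\,dA+\cO(\eps^{1/3})\|X\||W| .$$
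Consequently every $X$ has a unique decomposition $X_++\tilde W$ with $X_+\in\mathcal H_+$. It satisfies $\|X_+\|+|W|\lesssim\|X\|$ and
\begin{equation}\label{split}
B(X,X)=B(X_+,X_+)+\sum_kQ(W_k,W_k)+\cO(\eps^{1/3})\|X\|^2 .
\end{equation}

\medskip\noindent{\bf Step 3: the constraints.} The conditions defining $\mathcal N$ have norm $\lesssim1$. For $W\in\cK^{m+1}$, their values on $\tilde W$ are, up to $\cO(\rho|W|)$, the field $W_0$, the projections of the $W_i$ onto $\cK_i$, and the tangent vectors $W_i(p_i)-W_0(p_i)$. These data determine $W$, with a bound $\lesssim1$. This gives the right inverse.

It also shows that $\mathcal N$ is a graph, of norm $\lesssim1$, over $\mathcal H_+\oplus\mathcal E_-^{m+1}$. The $\cK$-components of $W$ do not contribute to the sum in (\ref{split}). So on $\mathcal N$ the form $B$ is within $\cO(\eps^{1/3})$ of the direct sum of the coercive form of Step 1 and $m+1$ copies of $Q|_{\mathcal E_-}$.
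\end{proof}

We will use the following fact from linear algebra several times. Suppose that a symmetric form vanishes identically on a finite-dimensional subspace $\mathcal U$ which meets its kernel only in zero. Then
\begin{equation}\label{LA}
\text{index}=\dim\mathcal U+\text{index on }\mathcal U^\perp/\mathcal U,\qquad\text{nullity}=\text{nullity on }\mathcal U^\perp/\mathcal U .
\end{equation}

\begin{proposition}\label{P:solve}
For each $a\in\mathcal P_m$ there is a critical point $(f,\ell,\mu)$ of $\mathcal L$, depending smoothly on $a$, with $f$ smooth and
$$\|f-f^0\|_{L^r_2}+|\ell-\ell^0|+|\mu|\lesssim\eps^{4/3}.$$
The Hessian of $\mathcal L$ there is nondegenerate, of index $(m+1)\lambda_0+4m+6$.
\end{proposition}

\begin{proof}
By Lemma \ref{L:linear}, the Hessian of $\mathcal L$ at $(f^0,\ell^0,0)$ has an inverse of norm $\lesssim1$ with respect to $\|X\|+|\mu|$. Its index is as stated, by (\ref{LA}) applied to the space of multipliers.

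A function $\Psi\in L^r$ defines a bounded functional on $\mathcal H$. So we can solve the linearized equations with $\Psi$ as the right side of the equation for $V$, and with arbitrary right sides in the finite-dimensional equations. By (iii), the solution satisfies
$$|\Delta V|\lesssim|\Psi|+\omega\bigl(|dV|+\omega|V|+\omega|\mu|\bigr)+|\ell|\sum_i\bigl(|\Delta\chi_i|+\omega|d\chi_i|\bigr).$$
Since $1/r=1/q+1/2$, H\"older's inequality and (\ref{norms}) give
$$\|V\|_{L^r_2}\lesssim\|\Psi\|_{L^r}+\|X\|+|\mu| .$$
Thus the Euler--Lagrange map of $\mathcal L$, with $f\in L^r_2$ and $\mathcal T\in L^r$, has a linearization whose inverse has norm $\lesssim1$. Its second derivative is $\lesssim1$ on a ball of fixed radius, by (\ref{norms}) and the inclusions $L^r_2\subset L^q_1\subset C^0$.

By Lemma \ref{L:error} and the contraction principle, there is exactly one zero within distance $\eps$ of $(f^0,\ell^0,0)$, and it satisfies the stated estimate. Uniqueness and the implicit function theorem give smooth dependence on $a$. Since $q>2$, elliptic regularity shows that $f$ is smooth. Finally, the Hessians at the exact and approximate solutions differ by $\cO(\eps^{4/3})$ as forms on $\mathcal H$, so they have the same index.
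\end{proof}

\section{The reduced energy}\label{S:reduced}

Let $I(a)$ be the value of $\mathcal L$ at the critical point of Proposition \ref{P:solve}. Since this point is critical, $dI$ is the partial derivative of $\mathcal L$ in $a$. To take this derivative we trivialize $N_{p_i}$ and $\cK_i$ locally in $p_i$.

\begin{lemma}\label{L:critical}
If $dI(a)=0$, then $\ell=0$, $\mu=0$ and $f$ is harmonic. Moreover, $\nul f$ is the nullity of $d^2I(a)$, and
$$\ind f=(m+1)\lambda_0+\ind d^2I(a)-m(d-2).$$
\end{lemma}

\begin{proof}
We have $\partial I/\partial b_i=-2\pi\ell_i$, so $\ell=0$. Then $\mathcal F=E(f)$, and the parameters $(p_i,\tau_i,\theta_i)$ enter $\mathcal L$ only through the four constraints
$$C_{i\alpha}=\int(f\circ\phi_i^{-1}-h)\cdot W_\alpha\,dA,\qquad\{W_\alpha\}\text{ a basis of }\cK_i .$$
We claim that the matrix of their partial derivatives in these four parameters is invertible.

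Varying a parameter composes $\phi_i^{-1}$ with the flow of a conformal vector field. For $\log\tau_i$ and $\theta_i$ we get the complex multiples of $w\partial_w$. Moving $p_i$ changes the coordinate $z$ by the flow of a field $\Xi=(\xi_0+\xi_1z+\xi_2z^2)\partial_z$, where $\xi_0\in\mathbb C$ is arbitrary and $|\xi_1|+|\xi_2|\le C|\xi_0|$. The resulting field is $\Xi-(\phi_i)_*\Xi$, and
$$\tau_i^2\bigl(\Xi-(\phi_i)_*\Xi\bigr)=\bar\xi_0e^{-\sqrt{-1}\,\theta_i}w^2\partial_w+O(\tau_i^2|\xi_0|).$$
After this rescaling the variation of the $W_\alpha$ is also $O(\tau_i^2|\xi_0|)$. The fields $w\partial_w$ and $w^2\partial_w$ span, over $\mathbb C$, the conformal fields vanishing at $p_i$. The map $f\circ\phi_i^{-1}$ is close to $h$ in $L^1$. So after an integration by parts, the rescaled matrix is close to the matrix of $L^2$ products of two bases of $\cK_i$. This proves the claim, and it follows that $\mu_i=0$ for $i\ge1$.

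Now $dE(f)V=-\int V\cdot\mu_0$. For each conformal field $\Xi$ the left side vanishes on $V=df(\Xi)$. As $f$ is $L^1$-close to $h$, these six fields form a complement to $\cK^\perp$. Hence $\mu_0=0$, and $f$ is harmonic.

We compute the Hessian of $\mathcal L$ in all the variables $(f,\ell,\mu,a)$ in two ways. Eliminating $(f,\ell,\mu)$ shows that it has the nullity of $d^2I$, and that its index is
$$(m+1)\lambda_0+4m+6+\ind d^2I .$$
On the other hand, let $\mathcal U$ be the space of variations of $a$, which has dimension $m(d+2)$. The Hessian pairs $\mathcal U$ trivially with itself and with the variations of $f$ and $\mu_0$. By the first part of the proof, it pairs $\mathcal U$ nondegenerately with the variations of $(\ell,\mu_1,\dots,\mu_m)$. The form on $\mathcal U^\perp/\mathcal U$ is therefore $d^2E(f)(V,V)+2\int V\cdot\mu_0$. Apply (\ref{LA}) to $\mathcal U$, and then to the variations of $\mu_0$. We find that the index is $m(d+2)+6+\ind f$ and the nullity is $\nul f$.
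\end{proof}

\begin{lemma}\label{L:expand}
Let
$$I_0=\sum_i\bigl(2\pi|b_i|^2\log\tau_i-4\pi\tau_i^2\cos\theta_i\bigr)-\pi\,\mathcal C(\bp,b).$$
Then $I-(m+1)E(h)-I_0$ is $\cO(\eps^{7/3})$. So are its derivatives along $\partial/\partial\theta_i$ and along the field $\mathcal R$ that generates the dilations of $(\tau,b)$.
\end{lemma}

\begin{proof}
The derivative of $I$ under dilation of $b$ alone is
$$-2\pi\sum\langle b_i,\ell_i\rangle=-2\pi\sum\langle b_i,\ell_i^0\rangle+\cO(\eps^{7/3}),$$
and the main term is the corresponding derivative of $I_0$.

To differentiate in $\tau_i$ or $\theta_i$, we may vary $f$ at the same time in any way, since it is critical. Let $\zeta(s)$ be smooth, equal to $2$ for $s\le-2$, to $1$ on $[-1,2]$ and to $0$ for $s\ge3$. When $\tau_i$ is replaced by $e^t\tau_i$, compose $f$ with $(s,\vartheta)\mapsto(s-t\zeta,\vartheta)$. When $\theta_i$ is replaced by $\theta_i+t$, compose it with $(s,\vartheta)\mapsto(s,\vartheta+t\zeta/2)$.

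In both cases $D$ changes by pullback under a diffeomorphism which is conformal outside $-2\le s\le3$. Each $f\circ\phi_k^{-1}$ changes only on a disc of radius $\lesssim\eps$, so the constraint terms have derivative $\lesssim\eps^2|\mu|$. Therefore, up to $\cO(\eps^{7/3})$,
$$\tau_i\frac{\partial I}{\partial\tau_i}=-\frac12\int\zeta'\bigl(|D_s|^2-|D_\vartheta|^2\bigr)ds\,d\vartheta,\qquad
\frac{\partial I}{\partial\theta_i}=\frac12\int\zeta'\langle D_s,D_\vartheta\rangle\,ds\,d\vartheta .$$
On $-2\le s\le3$ we have $D=d\gamma_i+\cO(\eps^{4/3})$ in $L^2$, $|d\gamma_i|\lesssim\eps$ and $g(f)=g(h(p_i))+\cO(\eps)$. For the constant metric $g(h(p_i))$,
$$|\partial_s\gamma_i|^2-|\partial_\vartheta\gamma_i|^2=|b_i|^2-4\tau_i^2\cos\theta_i,\qquad\langle\partial_s\gamma_i,\partial_\vartheta\gamma_i\rangle=-2\tau_i^2\sin\theta_i .$$
Since $\int\zeta'ds=-2$, the two derivatives are $2\pi(|b_i|^2-4\tau_i^2\cos\theta_i)$ and $4\pi\tau_i^2\sin\theta_i$, up to $\cO(\eps^{7/3})$. These are the derivatives of $I_0$.

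Finally, the ray $(t\tau,tb)$, $0<t\le1$, stays in $\mathcal P_m$. Along it $I\to(m+1)E(h)$ and $I_0\to0$ as $t\to0$. Integrating the estimate for $\mathcal R(I-I_0)$ along the ray finishes the proof.
\end{proof}

\section{Existence of infinitely many minimal two-spheres}\label{S:infinite}

\begin{proof}[Proof of Theorem \ref{T:glue}]
Take $\Omega$, $y_0$ and $H_0$ from Proposition \ref{P:min}. Let $\mathcal Q$ be the cube $|t|,|\theta_i|\le m^{-7}$ in $\R^{1+m}$. We regard $\mathcal D=\Omega\times\mathcal Q$ as a domain in the parameter space by setting
$$b_i=2e^{(H_0+t)/2}\beta_i,\qquad\tau_i^2=e^{H_0+t+x_i}|\beta_i|^2 .$$
On $\mathcal D$, the number $\eps^2$ is comparable to $e^{H_0}\le e^{-cm}$. So $\mathcal D\subset\mathcal P_m$ for large $m$. Substitution gives
$$I_0=4\pi e^{H_0+t}\Bigl(t-1-(H(y)-H_0)+\sum_i|\beta_i|^2e^{x_i}(1-\cos\theta_i)\Bigr).$$
Put $\hat I=(I-(m+1)E(h))/(4\pi e^{H_0})$. Note that $\partial/\partial t=\frac12\mathcal R$. After this normalization the errors in Lemma \ref{L:expand} are exponentially small in $m$, and so
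\begin{gather*}
\hat I=-1-(H(y)-H_0)+O(m^{-14}),\\
\frac{\partial\hat I}{\partial t}=e^tt+O(m^{-12}),\qquad
\frac{\partial\hat I}{\partial\theta_i}=e^{t+x_i}|\beta_i|^2\sin\theta_i+O(m^{-14}).
\end{gather*}
For a product metric, $-\nabla\hat I$ therefore points strictly inward along each face of $\Omega\times\partial\mathcal Q$. Moreover, there is a number $c_1$ with
$$\max_{\partial\Omega\times\mathcal Q}\hat I<c_1<\min_{\{y_0\}\times\mathcal Q}\hat I .$$

Both properties persist for a Morse function $\tilde I$ which is $C^2$-close to $\hat I$. They imply that the usual Morse inequalities hold for the pair $(\mathcal D,\{\tilde I\le c_1\})$. The cycle $\Omega\times\{0\}$ is nonzero in the mod $2$ homology of this pair, because it projects to the generator of the top homology of $(\Omega,\Omega\setminus y_0)$. Hence $\tilde I$ has a critical point of index $\dim\Omega=m(d+1)-1$.

Letting $\tilde I\to\hat I$, we obtain a critical point of $I$ at which $m(d+1)-1$ lies between the index and the index plus the nullity. Lemma \ref{L:critical} gives a harmonic map $f_m=f$ with
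$$\ind f\le(m+1)\lambda_0+3m-1\le\ind f+\nul f,$$
as required. Its energy is $(m+1)E(h)-4\pi e^{H_0}(1+o(1))$, and its image is within Hausdorff distance $\cO(\rho)$ of that of $h$.

It remains to show that $f$ has no branch points. Since $\ell=0$, we have $\ell^0=\cO(\eps^{4/3})$. By (\ref{match}), $f=\gamma_i+\cO(\eps^{4/3})$ uniformly where $|z|,|w|\le8\rho$. On a unit disc in $(s,\vartheta)$ centered in $Z_i$, the map $f$ thus has oscillation at most $C\tau_i\cosh s$, and $f-\gamma_i=o(\tau_i)$. The interior estimates for harmonic maps of small oscillation bound the second derivatives of $f$ by $C\tau_i\cosh s$. Interpolation gives $|d(f-\gamma_i)|=o(\tau_i\cosh s)$. But $|\partial_\vartheta\gamma_i|=|z+w|\ge\tau_i\cosh s$, because $\theta_i$ is small. So $df\ne0$ on $Z_i$.

On discs of radius $\rho/2$ centered in $P_k'$ we have $f\circ\phi_k^{-1}=h+\cO(\eps)=h+o(\rho)$, and the same argument applies. Being conformal with $df\neq0$, the map $f$ is an immersion.
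\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
A nontrivial branched cover of $S^2$ by itself has branch points, so each $f_m$ is prime. For large $m$ their areas are distinct, so they are geometrically distinct. As the metric is generic, Theorem \ref{T:glue} applies to any prime minimal two-sphere of positive index, and this proves 1. Genericity also gives $\nul f_m=0$, so that $\ind f_m=(m+1)(\lambda_0+3)-4$.

A compact manifold whose universal cover is not contractible contains a minimal two-sphere \cite{SU}, and hence a prime one. When $n\ge4$ and the isotropic curvature is positive, every minimal two-sphere has index at least $\lfloor n/2\rfloor-1\ge1$ by \cite{MM}. (The sharp bound is $n-3$ \cite{CW}.) A bumpy metric on $S^3$ contains an embedded minimal two-sphere of index one \cite{KL}; see also \cite[Theorem 5.1]{HK}. This proves 2.

For 3 we need a prime sphere with $\lambda_0=n-2$, and we have just cited this for $n=3$. In general, since $\pi_n(S^n)\neq0$, there is a minimal two-sphere of index at most $n-2$ \cite{MM}. The prime sphere that it covers has no larger index, as we see by pulling back variations. When $K_i>0$, every minimal two-sphere has index at least $n-2$ \cite[Theorem 5.1(1)]{MR}. Thus $\lambda_0=n-2$ and $\ind f_m=(m+1)(n+1)-4$.
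\end{proof}

\section{A contraction from the round sphere}\label{S:contract}

\begin{proof}[Proof of Theorem \ref{T:contract}]
Let $r$ be the distance from the given point $p$, and choose $r_0$ between $\pi/2$ and the injectivity radius at $p$. Let $\bar r$ be the distance from a point of $S^n$. On $\{\bar r\le r_0\}$, define $\Phi$ by identifying normal coordinates. By Rauch's theorem this is a $1$-Lipschitz diffeomorphism onto $\{r\le r_0\}$. We must extend it to a map from the remaining cap into $M'=\{r\ge r_0\}$.

The function $u=-\cos r$ is positive on $M'$ and smooth near $\partial M'$. By Hessian comparison, $\Hess u\le-ug$ in the barrier sense. Riemannian convolution preserves such an upper bound up to an arbitrarily small error, and it converges smoothly where $u$ is smooth \cite{GW}. So for any $\kappa\in(0,1)$ there is a smooth positive function $v$ on $M'$, equal to $u$ near $\partial M'$, with $\Hess v\le-\kappa vg$. Then $\psi=\kappa^{-1}\log v$ satisfies
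$$\Hess\psi\le-g-\kappa\,d\psi\otimes d\psi .$$
On the round cap, $\bar\psi=\log(-\cos\bar r)$ satisfies this with equality and with $\kappa=1$.

The gradient flows $\Psi_s$ of $\psi$ and $\bar\Psi_s$ of $\bar\psi$ preserve $M'$ and the cap for $s\ge0$. The map $(x,s)\mapsto\bar\Psi_s(x)$, for $\bar r(x)=r_0$, parametrizes the cap minus its center. Define
$$\Phi(\bar\Psi_s(x))=\Psi_s(\Phi(x)).$$
Fix $x$. In the coordinates $(x,s)$, let $\gamma_s$ and $\bar\gamma_s$ be the pullbacks of the metrics of $M$ and $S^n$. They are positive definite forms on the fixed space $T_x\{\bar r=r_0\}\oplus\R e$, where $e=\partial/\partial s$. Since $e$ maps to $\nabla\psi$,
$$\frac d{ds}\gamma_s(Y,Y)\le-2\gamma_s(Y,Y)-2\kappa\,\gamma_s(Y,e)^2 .$$
This Riccati inequality becomes linear for the inverse forms:
$$\frac d{ds}\gamma_s^{-1}\ge2\gamma_s^{-1}+2\kappa\,e\otimes e,\qquad\frac d{ds}\bar\gamma_s^{-1}=2\bar\gamma_s^{-1}+2\,e\otimes e .$$
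At $s=0$, the vector $e$ is orthogonal to the boundary for both forms, and its lengths are in the ratio $\kappa^{-1}$. Thus $\gamma_0^{-1}\ge\kappa^2\bar\gamma_0^{-1}$. By the differential inequality this persists for all $s$, so $\gamma_s\le\kappa^{-2}\bar\gamma_s$.

Hence $\Phi$ is $\kappa^{-1}$-Lipschitz, and it extends over the center of the cap. Each point with $r<r_0$ has exactly one preimage, so the degree is odd. Now let $\kappa\to1$ and apply the Arzel\`a--Ascoli theorem.
\end{proof}

\section{Embedded minimal two-spheres in pinched manifolds}\label{S:pinched}

Let $M$ be as in Theorem \ref{T:pinched}. By Klingenberg's theorem \cite{CE}, its injectivity radius is at least $\pi$. We begin with the usual monotonicity argument.

\begin{lemma}\label{L:area}
If a minimal two-sphere $f$ passes through a point $k$ times, counted with multiplicity, then $E(f)\ge4\pi k$.
\end{lemma}

\begin{proof}
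Let $r$ be the distance from the point. Let $w=\log(1-\cos r)$ for $r<\pi$, and let $w=\log2$ elsewhere. For $0<r<\pi$ we have $\cot r\,(g-dr^2)\le\Hess r\le r^{-1}g$. So $\nabla w=\cot(r/2)\nabla r$ is locally Lipschitz away from the point. In the metric induced by $f$, wherever $0<r<\pi$,
$$\Delta w\ge\frac{2\cos r-(1+\cos r)|\nabla r|^2}{1-\cos r}\ge-1 .$$
At a preimage of multiplicity $j$, the function $w\circ f$ is asymptotic to $2j\log|z|$, with flux $4\pi j$. The divergence theorem gives the result.
\end{proof}

Thus every minimal two-sphere has area at least $4\pi$, and those of area less than $8\pi$ are embedded.

We use the Sacks--Uhlenbeck energy
$$E_\alpha(f)=\frac12\int\bigl((1+|df|^2)^\alpha-1\bigr)dA$$
on $\mathcal M=L^{2\alpha}_1(S^2,M)$, with the unit round metric on $S^2$. It is invariant under $O(3)$. A transformation $T\in\widehat{\mathcal G}$ determines a point $x$ of hyperbolic three-space, and its conformal factor at $\xi\in S^2$ is $e^{-B_\xi(x)}$, where $B_\xi$ is the Busemann function. Hence
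$$E_\alpha(f\circ T^{-1})=\frac\alpha2\int_{S^2}|df|^2\int_0^1\bigl(1+\sigma|df|^2e^{2B_\xi(x)}\bigr)^{\alpha-1}d\sigma\,dA .$$
Differentiating in $x$, we recover the center of mass condition of \cite[Lemma 2.1]{MR}: for $\alpha>1$, critical points satisfy
\begin{equation}\label{balance}
\int_{S^2}\xi\,\psi_\alpha(|df|^2)\,dA=0,\qquad\psi_\alpha(t)=\int_0^t\sigma(1+\sigma)^{\alpha-2}d\sigma .
\end{equation}
The derivative of $E_\alpha(f\circ T^{-1})$ in $\alpha$ at $\alpha=1$ is $E(f)+W_f(x)$, where
$$W_f(x)=\frac12\int_{S^2}|df|^2\int_0^1\log\bigl(1+\sigma|df|^2e^{2B_\xi(x)}\bigr)d\sigma\,dA .$$
The integrand is increasing and strictly convex in $B_\xi$ where $df\neq0$, and $\Hess B_\xi=g_{\rm hyp}-dB_\xi^2$. So for nonconstant $f$, the function $W_f$ has positive definite Hessian. It is proper by Fatou's lemma. Its unique critical point is characterized by (\ref{balance}) with $\alpha=1$. Each $\widehat{\mathcal G}$-orbit therefore contains exactly one $O(3)$-orbit of maps satisfying that condition.

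\begin{lemma}\label{L:compact}
Let $c<8\pi$, and let $\alpha_j\ge1$ tend to $1$. Let $f_j$ be nonconstant critical points of $E_{\alpha_j}$ that satisfy (\ref{balance}) and $E_{\alpha_j}(f_j)\le c$. Then a subsequence converges smoothly to a minimal two-sphere.
\end{lemma}

\begin{proof}
By \cite[\S\S3--4]{SU}, the energies $E(f_j)$ are bounded away from zero, and a subsequence converges smoothly off a finite set to a harmonic map. A minimal two-sphere bubbles off at each point where convergence fails. The energies of the limit and the bubbles sum to at most $c$.

Suppose that convergence fails somewhere. By Lemma \ref{L:area} it fails at only one point, and the limit is constant. The measures $\psi_{\alpha_j}(|df_j|^2)dA$ then tend to zero away from that point. Their mass near the point is bounded below, since $\psi_\alpha(t)\ge t/2-1$. This contradicts (\ref{balance}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pinched}]
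Assume the hypothesis of 2. By Lemma \ref{L:compact}, there are finitely many geometrically distinct minimal two-spheres of area at most $4\pi/\delta$. We can also choose $c\in(4\pi/\delta,8\pi)$ so that there are no others of area at most $c$.

Let $h$ be one of them, satisfying (\ref{balance}). We apply the Lyapunov--Schmidt reduction in $C^{2,1/2}$ along the nondegenerate critical manifold $h\circ\widehat{\mathcal G}$, as in \cite[Theorem 2.2]{MR}. Critical points of $E_\alpha$ near $h\circ O(3)$ correspond to those of an $O(3)$-invariant function on that manifold, which in $C^2$ has the form
$$\text{constant}+(\alpha-1)W_h+O((\alpha-1)^2).$$
Since $W_h$ has a nondegenerate minimum, for $\alpha$ near $1$ there is exactly one critical orbit nearby. It is nondegenerate and has index $\ind h$. It is a free orbit because its members are embeddings. By Lemma \ref{L:compact}, these orbits contain all the nonconstant critical points in $\mathcal M^c=\{E_\alpha\le c\}$.

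Fix such an $\alpha>1$, and a small $\epsilon>0$. We use Uhlenbeck's Morse theory \cite{U}, in the equivariant form of \cite[\S\S4 and 8]{MR}. Each nondegenerate free orbit of index $\lambda$ contributes one generator in degree $\lambda$. So the number of our spheres of index $\lambda$ is at least
$$\dim H^\lambda_{O(3)}(\mathcal M^c,\mathcal M^\epsilon;\Z_2).$$

To bound this below, let $Y$ be the space of pairs $(A,v)$, where $A:\R^3\to\R^{n+1}$ is a linear isometry, $v$ is orthogonal to its image and $|v|\le1$. The group $O(3)$ acts freely on $Y$, and the quotient is an $(n-2)$-disc bundle over $G_3(\R^{n+1})$.

After rescaling to $K_r\ge1$, the injectivity radius of $M$ is at least $\pi\sqrt\delta>\pi/2$. So Theorem \ref{T:contract} and mollification give a smooth map $\Phi:S^n\to M$ of odd degree, with Lipschitz constant arbitrarily close to $\delta^{-1/2}$. Send $(A,v)$ to the map
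$$\xi\mapsto\Phi\bigl(v+\sqrt{1-|v|^2}\,A\xi\bigr).$$
If $\alpha$ was chosen close enough to $1$, this defines an equivariant map $j:(Y,\partial Y)\to(\mathcal M^c,\mathcal M^\epsilon)$, which takes $\partial Y$ to constant maps.

Pull back the generator of $H^n(M;\Z_2)$ by the evaluation map $\mathcal M\times S^2\to M$, and integrate over $S^2$. This gives a class in $H^{n-2}_{O(3)}(\mathcal M;\Z_2)$. The maps in $\mathcal M^\epsilon$ have small oscillation, so they deform equivariantly to constants, and the class vanishes on $\mathcal M^\epsilon$. It therefore lifts to a relative class $\Upsilon$.

Consider the disc in $Y$ on which $A$ is fixed. Close it up with a hemisphere of constant maps into $S^n$. The round two-spheres in the resulting cycle pass exactly once through a generic point of $S^n$. So the value of $j^*\Upsilon$ on the disc is the degree of $\Phi$ mod $2$, and $j^*\Upsilon$ is the Thom class.

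The ring $H^*(G_3(\R^{n+1});\Z_2)$ is generated by classes from $BO(3)$, and it has dimension $p_3(k)$ in degree $k$ \cite{MS}. Multiplying $\Upsilon$ by these classes shows that $j^*$ is onto. By the Thom isomorphism, its target has dimension $p_3(\lambda-n+2)$ in degree $\lambda$. This proves 2.

If there were no minimal two-sphere of area at most $4\pi/\delta$, the hypothesis of 2 would hold vacuously and its conclusion would fail. Together with Lemma \ref{L:area}, this proves 1.

For 3, multiply the round metric by $1+t\,x\cdot Sx$, where $S$ is a symmetric matrix with distinct eigenvalues, and rescale so that $\max K_r=1$. Let $\delta=\min K_r$, which tends to $1$ as $t\to0$. The proof of Lemma \ref{L:compact} applies to smoothly converging metrics. So the minimal two-spheres of area at most $4\pi/\delta$ converge to great spheres as $t\to0$.

Modulo $\widehat{\mathcal G}$, the great spheres form a nondegenerate critical manifold $G_3(\R^{n+1})$ of index $n-2$. The first order change in area on this manifold is, up to an additive constant, a positive multiple of $P\mapsto\operatorname{tr}(S|_P)$. This is a Morse function with exactly $p_3(k)$ critical points of index $k$. For small $t>0$, the Lyapunov--Schmidt reduction gives one nondegenerate minimal two-sphere of index $n-2+k$ for each of them, and no others of area at most $4\pi/\delta$.
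\end{proof}

\end{document}
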